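\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}\newcommand{\E}{\mathcal E}\newcommand{\un}{{\underline n}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sur}{Sur}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Conf}{Conf}\DeclareMathOperator{\Hur}{Hur}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\coker}{coker}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Moments of class groups of extensions of global function fields containing roots of unity}
\author{Claude}
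\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sawin and Wood have conjectured the moments of class groups of $\Gamma$-extensions of a number field containing roots of unity, on the basis of a $q\to\infty$ theorem over $\F_q(t)$. We prove the function field form of their prediction for the $H$-moment over every global function field whose constant field has order $q\geq(16|\Gamma||H|)^2$ prime to $|\Gamma||H|$. The genus and the set of infinite places are arbitrary, finitely many local conditions may be imposed, and $H$ may be non-abelian. The main input is a bound on the unstable Betti numbers of Hurwitz spaces of an arbitrary surface with boundary.
\end{abstract}

\maketitle

\section{Introduction}

The conjectures of Cohen and Lenstra \cite{CL} and Cohen and Martinet \cite{CM} describe the class groups of the $\Gamma$-extensions of a number field $K_0$, but they need correction at primes dividing the number of roots of unity in $K_0$. Sawin and Wood \cite[Conjecture 1.1]{SW} proposed such a correction. If $K_0$ has $u$ infinite places and $w$ roots of unity, and $H$ is a finite $\Gamma$-module of order prime to $|\Gamma|$ with $H^\Gamma=0$, they predict that the class group of a $\Gamma$-extension split at infinity has on average $|(\wedge^2H)^\Gamma[w]|/|H|^u$ surjections to $H$. Their theorem in this direction \cite[Theorem 3.1]{SW} has $K_0=\F_q(t)$ and $u=1$, and lets $q\to\infty$ first. The step from the theorem to the conjecture \cite[Section 4]{SW} assumes that the limit in $q$ can be dropped, that the genus of the base is irrelevant, that local conditions are irrelevant, and that each further infinite place divides the moment by $|H|$.

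In this paper we prove all four assumptions over function fields, once $q$ exceeds an explicit quadratic function of $|\Gamma||H|$.

Let $\Gamma$ be a non-trivial finite group, and $K_0$ a global function field with constant field $\F_q$, where $(q,|\Gamma|)=1$. A $\Gamma$-extension $K/K_0$ is \emph{regular} if its constant field is $\F_q$. A \emph{weight} is a function $\wt:\Gamma\setminus\{1\}\to\Z_{>0}$ whose value at $\gamma$ depends only on the conjugacy class of $\langle\gamma\rangle$. Following Loughran and Santens \cite{LS}, we call it \emph{balanced} if the elements of least weight generate $\Gamma$. The \emph{height} of $K$ is $\sum_v\wt(\gamma_v)\deg v$, where $v$ runs over the ramified places and $\gamma_v$ generates an inertia group at $v$. The weight $\wt=1$ is balanced, and orders fields by the radical of the discriminant, as in \cite{SW}.

A \emph{local specification} is a finite set $T$ of places, with a homomorphism $\rho_v:\Gal_{K_{0,v}}\to\Gamma$ for each $v\in T$. Let $\Gamma_v$ be the image of $\rho_v$. The specification is \emph{realizable} if some homomorphism $\Gal_{K_0}\to\Gamma$, surjective or not, restricts to a conjugate of each $\rho_v$. This holds, for instance, if all $\rho_v$ are trivial. Let $\E(x)$ be the set of isomorphism classes of regular $\Gamma$-extensions of $K_0$ of height at most $x$ with the specified local behavior. For $S\subset T$, let $\Cl_S(K)$ be the divisor class group of $K$ modulo the places above $S$. When $S\neq\emptyset$, it is the class group of the ring of $S$-integers of $K$.

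\begin{theorem}\label{T:main}
Let $H$ be a finite $\Z[\Gamma]$-module with $(|H|,|\Gamma|)=1$ and $H^\Gamma=0$. Let $K_0$ be any global function field whose constant field $\F_q$ satisfies
\[
(q,|\Gamma||H|)=1\qquad\text{and}\qquad q\geq(16|\Gamma||H|)^2 .
\]
Fix a balanced weight, a realizable local specification on $T$, and a subset $S\subset T$. Then $\E(x)$ is non-empty for large $x$, and
\[
\lim_{x\to\infty}\frac{\sum_{K\in\E(x)}|\Sur_\Gamma(\Cl_S(K),H)|}{|\E(x)|}
=\frac{|(\wedge^2H)^\Gamma[q-1]|}{\prod_{v\in S}|H^{\Gamma_v}|}.
\]
\end{theorem}

If $S$ consists of $u$ places that are required to split completely, the denominator is $|H|^u$, as Sawin and Wood predict.

Theorem~\ref{T:main} is the abelian case of the next result. Let $G_S(K)$ be the Galois group of the maximal unramified extension of $K$ that is split completely above $S$ and has degree prime to $|\Gamma|$. By the Schur--Zassenhaus theorem, it has an action of $\Gamma$, unique up to conjugation. As in \cite{LWZB}, a finite group $H$ with an action of $\Gamma$ is \emph{admissible} if $(|H|,|\Gamma|)=1$ and the elements $h^{-1}\gamma(h)$ generate $H$.

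\begin{theorem}\label{T:nonab}
Let $H$ be an admissible $\Gamma$-group. Under the remaining hypotheses of Theorem~\ref{T:main},
\[
\lim_{x\to\infty}\frac{\sum_{K\in\E(x)}|\Sur_\Gamma(G_S(K),H)|}{|\E(x)|}
=\frac{|H_2(H,\Z)^\Gamma[q-1]|\,|H^\Gamma|}{\prod_{v\in S}|H^{\Gamma_v}|}.
\]
\end{theorem}

We also obtain the conjectured distribution with the height going to infinity first, uniformly in the base field.

\begin{corollary}\label{C:dist}
Let $p\nmid|\Gamma|$ be prime, let $r,u\geq1$, and let $\nu$ be the measure of \cite[Theorem 8.3]{SW} for $\Gamma,p,r,u$. For each $\epsilon>0$ there is a $q_0$ with the following property. Suppose that $q\geq q_0$ is prime to $|\Gamma|$ and that $p^r$ exactly divides $q-1$. Take any $K_0$ with constant field $\F_q$, any balanced weight, any realizable local specification, and any $S\subset T$ consisting of $u$ places with $\rho_v$ trivial. Let $\nu_x$ be the distribution of $(\Cl_S(K)/\Cl_S(K_0))[p^\infty]$ for $K\in\E(x)$. Then
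\[
\limsup_{x\to\infty}\sum_V|\nu_x(V)-\nu(V)|\leq\epsilon .
\]
\end{corollary}

\subsection{Previous work}
The approach through the homology of Hurwitz spaces is due to Ellenberg, Venkatesh, and Westerland \cite{EVW}. The $q\to\infty$ moments over $\F_q(t)$ were found in \cite{LWZB,Liu,SW}. Wood \cite{W18} studied local conditions for quadratic extensions, and Liu and Willyard \cite{LW} studied extensions that are not split at $\infty$.

Landesman and Levy removed the limit in $q$, first for $|\Gamma|=2$ \cite{LL1} and then for all $\Gamma$ \cite{LL2}. They prove Theorem~\ref{T:nonab} for $K_0=\F_q(t)$, $S=T=\{\infty\}$, $\rho_\infty$ trivial, and $\wt=1$, when $q$ exceeds a constant depending on $\Gamma$ and $H$. Sawin and Wood \cite{SW2} refine this, still over $\F_q(t)$. For quadratic extensions of $\F_q(t)$, Ma \cite{Ma} obtains an explicit stable range, whose slope depends on the rank of $H$. Willyard \cite{Wil} conjectures the moments of Theorem~\ref{T:nonab} over an arbitrary global field, for $|H|$ prime to the class number and the number of roots of unity, and poses the function field case as a problem. Over bases of positive genus we know only of results for particular small groups, such as \cite{DW}. We have not found a bound on $q$ that is polynomial in $|\Gamma||H|$ in this literature, even over $\F_q(t)$.

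Hurwitz spaces of surfaces of positive genus were studied by Ellenberg and Landesman \cite{EL}. Landesman and Levy \cite{LL3} proved that their homology stabilizes and computed its stable value. In particular, Section~\ref{S:stable} is a variant of results in \cite{LL3}; we deduce the form we need from the case of the disc. The use of arc complexes to prove stability, and of iterated cones of stabilization maps, comes from \cite{EVW,RW,LL2}. What we add on the topological side is the estimate of Section~\ref{S:unstable}.

\subsection{Further remarks}

\begin{remark}
The full function field analog of \cite[Conjecture 1.1]{SW} would be Theorem~\ref{T:main} with no lower bound on $q$. We do not prove this. For a fixed $K_0$ we obtain the moments with $|H|\leq\sqrt q/(16|\Gamma|)$, and so Corollary~\ref{C:dist} gives the distribution only approximately. When $|\Gamma|=2$, the Hurwitz space with $n$ branch points has degree about $|H|^n$ over the configuration space, while Deligne's bound saves at most $q^{n/2}$. We therefore do not expect an argument that bounds each Frobenius eigenvalue separately to improve the exponent of $|H|$.
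\end{remark}

\begin{remark}
Regularity is automatic if a place of degree $1$ is required to split completely, as in \cite[Theorem 3.1]{SW}. In general it excludes fields containing certain fixed extensions of $K_0$, in line with \cite[Remark 1.3]{SW}.
\end{remark}

\subsection{Outline of the paper}
Section~\ref{S:example} gives an example. In Section~\ref{S:top} we state our topological theorem, and show that stabilization maps for conjugate elements agree up to nilpotents. In Section~\ref{S:unstable} we bound the unstable homology, by removing the allowed labels from an arc complex one at a time. Section~\ref{S:stable} treats the stable homology and the components. In Section~\ref{S:count} we count points over $\F_q$, and in Section~\ref{S:proofs} we prove the results above.

\subsection{Notation}
We write $\Gal_F$ for the absolute Galois group of $F$; homomorphisms from it are continuous. We write $A[m]$ for the $m$-torsion of an abelian group $A$, and $Z_G(\rho)$ for the centralizer in $G$ of the image of $\rho$. Homology of spaces has rational coefficients unless others are shown, and $b_i$ is the $i$th Betti number. For $\un=(n_1,\dots,n_b)$ we put $|\un|=\sum n_j$ and $\min\un=\min_jn_j$, and $\underline1_j$ is the $j$th standard basis vector.

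\section{Example: $\Gamma=C_7$}\label{S:example}

Let $V_1,V_2$ be the two dual three-dimensional irreducible representations of $C_7$ over $\F_2$. Then $(\wedge^2V_i)^\Gamma=0$, while $(\wedge^2(V_1\times V_2))^\Gamma$ has order $8$. Let $q\geq7168^2$ be prime to $14$, let $K_0$ have any genus, and suppose that exactly $u$ places of $S$ are required to split. The other places of $S$ have $\Gamma_v=\Gamma$ and do not affect the moments. By Theorem~\ref{T:main}, the $V_1$-moment and the $V_2$-moment of $\Cl_S(K)$ are both $8^{-u}$, and the $V_1\times V_2$-moment is $8\cdot8^{-2u}$. So the correlation between dual representations predicted in \cite{SW} holds over each of these fields $K_0$.

\section{Hurwitz spaces of surfaces}\label{S:top}

Let $G$ be a finite group, and $c\subset G\setminus\{1\}$ a generating set that is a union of conjugacy classes $c_1,\dots,c_b$. Choose $g_j\in c_j$, and a divisor $e$ of $|G|$ such that $g^e=1$ for all $g\in c$. Put
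\[
\kappa=|c|,\qquad s=\frac1{16\kappa},\qquad t=\frac32 .
\]
Let $\Sigma$ be a compact connected oriented surface with non-empty boundary. Fix a closed interval $I\subset\partial\Sigma$ with an endpoint $*$. Fix also finitely many marked points in $\partial\Sigma\setminus I$, at least one on each boundary circle not containing $I$. Implied constants may depend on all of these data.

A \emph{cover} is a finite set $D$ in the interior of $\Sigma$ together with a principal $G$-bundle $P$ on $\Sigma\setminus D$, trivialized over $I$ and the marked points, whose monodromy around each point of $D$ lies in $c$. Its \emph{type} is $\un$ if $n_j$ points have monodromy in $c_j$. Its \emph{boundary datum} is its restriction to $\partial\Sigma$, with the trivializations. Let $\M^+$ be the space of covers and $\M$ the subspace where $P$ is connected. We write $\M_\un$ for the part of type $\un$, and $\M_n$ for the part with $|D|=n$. The space $\M_\un$ is a finite covering of the space $\Conf_\un$ of configurations in the interior of $\Sigma$ with $n_j$ points of color $j$.

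Gluing in at $*$ a disc with one branch point of monodromy $g\in c$ gives a map $x_g:\M^+\to\M^+$. Gluing in along $I$ a disc with $e$ branch points of monodromy $(g,\dots,g)$ gives a map $y_g$, which preserves the boundary datum. Both maps preserve $\M$. On homology, $y_g$ does not depend on where in $I$ the disc is attached, so $y_g=x_g^e$ and $y_g$ commutes with every $x_h$. Put $y_j=y_{g_j}$.

We recall the lifting invariant of Ellenberg, Venkatesh, and Westerland. Let $\hat G$ be the group with generators $[g]$, $g\in c$, and relations $[g][h][g]^{-1}=[ghg^{-1}]$. It is a central extension of $G$. Let $H_2(G,c)$ be the kernel of the natural map $\hat G\to G\times\Z^b$. By \cite[Theorem 2.5]{W21}, it is isomorphic to the quotient of $H_2(G,\Z)$ by the classes of commuting pairs $(g,h)$ with $g\in c$. Let
\[
\tilde G=\hat G/\langle[g_1]^e,\dots,[g_b]^e\rangle,\qquad A=\ker(\tilde G\to G).
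\]
Then $A$ is finite and central, it contains $H_2(G,c)$, and $A/H_2(G,c)$ embeds in $(\Z/e)^b$.

For each boundary datum, fix a lift to a $\tilde G$-bundle on $\partial\Sigma$. On a small circle around a branch point, $P$ has a unique lift with monodromy of the form $[g]$. Let $\Sigma'$ be $\Sigma$ with the discs inside these circles removed. We define
\[
\inv(P)\in H^2(\Sigma',\partial\Sigma';A)=A
\]
to be the obstruction to extending all these lifts over $\Sigma'$. It is locally constant on $\M^+$, and is unchanged by $y_g$ because $[g]^e=1$ in $\tilde G$.

\begin{theorem}\label{T:top}
The following hold, uniformly in $\un$.
\begin{enumerate}
\item We have $\sum_is^ib_i(\M_\un)=O(1)$.
\item For each component $Z$ of $\M_\un$, we have $\sum_is^i\bigl(b_i(Z)-b_i(\Conf_\un)\bigr)=O(t^{-\min\un})$.
\item There is an $m_0$ with the following property. Let $\min\un\geq m_0$, and let $P_0\in\M^+$ have type congruent to $\un$ modulo $e$. Then $\inv$ is a bijection from the set of components of $\M_\un$ with the boundary datum of $P_0$ to the coset $\inv(P_0)+H_2(G,c)$.
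\end{enumerate}
\end{theorem}

The proof ends in Section~\ref{S:stable}. The first step uses the connectedness of $P$.

\begin{lemma}\label{L:nilp}
If $g,h\in c$ are conjugate, then $(y_g-y_h)^{2i+1}=0$ on $H_i(\M)$.
\end{lemma}

\begin{proof}
Let $k=2i+1$. Let $\mathcal P$ be the space of connected covers $P$ with $k$ ordered points of $P$ that have distinct images in the interior of $\Sigma$. The group $G^k$ acts freely on $\mathcal P$. Fix a framing of $\Sigma$. Each of the $k$ points trivializes $P$ over a small disc, and we can replace that disc by the standard disc with $e$ branch points of monodromy $g$. This defines a map $\mu:\mathcal P\to\M$.

For $a\in G^k$, let $\sigma_a:\M\to\mathcal P$ attach a collar along $I$ and put $k$ points over it, in the sheets $a_1,\dots,a_k$. Then $\mu\sigma_a$ induces the product of the operators $y_{g'}$, where $g'$ runs over the conjugates of $g$ by $a_1,\dots,a_k$. Let $a_0$ conjugate $g$ to $h$; we may assume $a_0\ne1$. For $z\in H_i(\M)$, we get
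\[
(y_g-y_h)^kz=\mu_*\omega,\qquad\omega=\sum_{a\in\{1,a_0\}^k}(-1)^{\#\{l:a_l=a_0\}}\sigma_{a*}z .
\]
Averaging over any one factor of $G^k$ kills $\omega$. Hence $\omega$ lies in the summand $H_i(\mathcal P/G^k;W^{\boxtimes k})$ of $H_i(\mathcal P)$, where $W$ is the local system associated to $P$ and the augmentation ideal of $\Q[G]$. We show that this summand is zero.

The fiber of $\mathcal P/G^k\to\M$ is the space $F$ of $k$ distinct ordered points in $\Sigma^\circ=\operatorname{int}\Sigma\setminus D$. By the Serre spectral sequence and the self-duality of $W$, it suffices to show that $H^m(F;W^{\boxtimes k})=0$ for $m<k/2$. Let $\iota:F\to(\Sigma^\circ)^k$ be the inclusion. The sheaf $R^l\iota_*\Q$ is a direct sum of constant sheaves on the diagonals indexed by partitions of $\{1,\dots,k\}$ into $k-l$ blocks \cite{Tot}. Such a partition has at least $k-2l$ singletons. Since $P$ is connected, $H^0(\Sigma^\circ;W)=0$. By the K\"unneth formula, $W^{\boxtimes k}\otimes R^l\iota_*\Q$ has no cohomology in degrees below $k-2l$. So each non-zero term in the Leray spectral sequence of $\iota$ has total degree at least $\max(l,k-l)\geq k/2$.
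\end{proof}

\section{Bounds on the unstable homology}\label{S:unstable}

\subsection{Complexes of labeled arcs}
Choose distinct interior points $*_1,\dots,*_b$ of $I$. Given a cover, we consider isotopy classes of collections of embedded arcs that run from $*,*_1,\dots,*_b$ to distinct points of $D$, and whose interiors are disjoint from each other, from $D$, and from $\partial\Sigma$. The \emph{label} of an arc is the monodromy of the loop that follows it, circles its endpoint, and returns. A \emph{cluster of color $j$} is a collection of $e$ arcs from $*_j$, all with label $g_j$.

A \emph{system} consists of at most one cluster of each color and any number of arcs from $*$, such that $P$ is connected over the complement of all the arcs. We order the arcs from $*$ starting on the side of $I$. Their labels form the \emph{word} of the system. The \emph{degree} of a system is its number of clusters plus the length of its word.

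For $d\subset c$, let $C^d$ be the complex of local systems on $\M$ whose stalk has as basis the systems whose word has all its letters in $d$, including the empty system. The differential is the alternating sum of the deletions of one cluster or of one arc from $*$, with the clusters listed first. Put
\[
N^d_i(n)=H_i(\M_n;C^d).
\]

We use the following standard cutting principle. The surface braid group acts transitively on collections with a given number of arcs from each base point, and the stabilizer is the braid group of the cut surface. A cover is determined by the labels and by its restriction to the cut surface, and these can be prescribed freely. The trivialization over $I$ extends around a cluster since $g_j^e=1$. We identify the cut surface with $\Sigma$ by shrinking the arcs into the boundary, which is compatible with cutting in stages. Thus the covering space of $\M_n$ that parametrizes systems with a given word and given colors of clusters is homotopy equivalent to $\M_{n-m}$, where $m$ is the total number of arcs.

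For a word $v$ in $c$ of length $p$, let $C^d(v)$ be spanned by the systems with word $wv$, where $w$ is a word in $d$. In $C^d(v)$ the last $p$ arcs are not counted in the degree and are never deleted. Cutting along them gives
\begin{equation}\label{E:cut}
H_i(\M_n;C^d(v))=N_i^d(n-p).
\end{equation}
For $u\in c$, forgetting the last arc is a chain map $C^d(u)\to C^d$. We denote the induced map by $x_u:N_i^d(n-1)\to N^d_i(n)$.

\begin{lemma}\label{L:ops}
Let $d\subset c$ and $u,u'\in c$.
\begin{enumerate}
\item If $u\in d$, then $x_u=0$ on $N^d$.
\item The forgetful maps $C^d(u,u')\to C^d(u')$ and $C^d(u,u')\to C^d(u)$ induce $x_u$ and $x_{uu'u^{-1}}$ respectively. In particular, $x_{u'}x_u=x_ux_{uu'u^{-1}}$.
\item For each $i$, the operator $x_u$ is nilpotent on $\bigoplus_nN_i^d(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inclusion $C^d(u)\to C^d$ raises degrees by one, and is, up to signs, a null-homotopy of the forgetful map.

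(2) The first assertion is the definition of $x_u$, on the surface cut along the second arc. Now cut along the first arc instead. The second arc starts at a new corner, separated from $*$ by the two sides of the cut. Sliding its initial point back to $*$ along the boundary conjugates its label by $u$. We fix our orientation conventions so that the new label is $uu'u^{-1}$. This gives the second assertion, and forgetting both arcs in the two possible orders gives the relation.

(3) Let $u\in c_j$. Filter $C^d$ by the length of the word plus the number of clusters of colors other than $j$. By cutting, the graded pieces are sums of shifted mapping cones of $y_j$ on the chains of $\M$. Finitely many of them contribute to $N_i^d$. The operator $x_u$ respects the filtration. On the summand with word $w$ it is given, as in (2), by $x_{u''}$ for a conjugate $u''$ of $u$ depending only on $w$. By Lemma~\ref{L:nilp}, $x_{u''}^e=y_{u''}$ is nilpotent on the kernel and cokernel of $y_j$ on each $H_m(\M)$. The claim follows.
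\end{proof}

For $-1\leq k\leq\infty$, put
\[
\|N^d\|_k=\sum_{0\le i\leq k}\ \sum_{n\ge0}s^it^n\dim N_i^d(n).
\]
We will show that $\|N^d\|_\infty$ is finite by descending induction on $d$.

\begin{lemma}\label{L:base}
We have $\|N^c\|_\infty<\infty$.
\end{lemma}

\begin{proof}
Fix a connected cover with $n$ branch points. Let $C$ be the complex spanned by all collections $\sigma$ of arcs from $*$, with no connectedness condition, graded by the number of arcs. The simplicial complex of such collections is $(n-2)$-connected \cite[Proposition 7.2]{HW}, so $C$ has no homology in degrees below $n$.

Let $G(\sigma)$ be the monodromy group, based at $I$, of the complement of $\sigma$. Deleting an arc can only enlarge it. For a subgroup $G'$, let $C_{\leq G'}$ be the quotient of $C$ spanned by the $\sigma$ with $G(\sigma)\subset G'$, and let $C_{=G'}\subset C_{\leq G'}$ be the subcomplex where $G(\sigma)=G'$.

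Write $\sigma=(\sigma_1,\sigma_2)$, where $\sigma_2$ begins at the first arc with label outside $G'$ and is empty if there is none. Filter $C_{\le G'}$ by $|\sigma_2|$. The group $G(\sigma_2)$ is generated by $G(\sigma)$ and the labels of $\sigma_1$. So a given $\sigma_2$ occurs only if $G(\sigma_2)\subset G'$, and then every collection $\sigma_1$ in the cut surface is allowed. The corresponding graded piece is the complex $C$ of the cut surface, shifted by $|\sigma_2|$. Hence $C_{\leq G'}$ has no homology in degrees below $n$. The quotient $C_{\leq G'}/C_{=G'}$ is filtered by the $C_{=G''}$ with $G''\subsetneq G'$. By induction, $C_{=G'}$ has no homology in degrees below $n-\log_2|G'|$.

Now filter $C^c$ by the number of clusters, cut along the clusters, and take $G'=G$. We find that $N_i^c(n)=0$ for $i<n-eb-\log_2|G|$.

Finally, cut $\Sigma$ into a square along $r$ arcs. Recording the number of points on each arc, and the Fox--Neuwirth cell of the points in the square, divides the configuration space of $n$ points into at most $(n+1)^r2^n$ open cells. The space $\M_n$ is an oriented manifold covering it with degree $O(\kappa^n)$, so $\sum_ib_i(\M_n)=O((n+1)^r(2\kappa)^n)$. Summing over words and clusters gives the same bound for $\sum_i\dim N_i^c(n)$. Since $2\kappa st<1$, the lemma follows.
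\end{proof}

\subsection{Removing one label}

\begin{proposition}\label{P:finite}
For every $d\subset c$, we have $\|N^d\|_\infty<\infty$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:base}, we may assume that $d\neq c$ and that the claim holds for all larger subsets. Write $N=N^d$. It suffices to find $B<\infty$ and $\theta<1$ with
\begin{equation}\label{E:rec}
\|N\|_k\leq B+\theta\|N\|_{k-1}\qquad\text{for all }k\geq0,
\end{equation}
since $\|N\|_{-1}=0$. Put $z=\kappa st=3/32$. In this proof we abbreviate $H_i(\M_n;-)$ to $H_i(-)$.

Let $u\in c\setminus d$ and $d'=d\cup\{u\}$. The \emph{tail} of a word in $d'$ is the part that begins at its first $u$. Filter $C^{d'}$ by the length of the tail. By \eqref{E:cut}, a tail of length $p$ contributes $N_{i-p}(n-p)$ to the $i$th homology of the associated graded complex. The tails of length at most $1$ span a subcomplex $E_1$, the mapping cone of $x_u$. The cokernel of $x_u$ in $N_i(n)$ embeds in $H_i(E_1)$, so the long exact sequence of $E_1\subset C^{d'}$ gives
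\begin{equation}\label{E:coker}
\dim\frac{N_i(n)}{x_uN_i(n-1)}\leq\dim N_i^{d'}(n)+\sum_{p\geq2}\kappa^{p-1}\dim N_{i+1-p}(n-p).
\end{equation}
This holds for every $u\notin d$. Fix one such $u$.

\emph{Case 1: $udu^{-1}\neq d$.} Choose $g\in d$ with $u'=ugu^{-1}\notin d$. By Lemma~\ref{L:ops}, $x_ux_{u'}=x_gx_u=0$. So the image of $x_u$ is a quotient of the cokernel of $x_{u'}$, and
\[
\dim N_i(n)\leq\dim\frac{N_i(n)}{x_uN_i(n-1)}+\dim\frac{N_i(n-1)}{x_{u'}N_i(n-2)}.
\]
Apply \eqref{E:coker} to $u$ and $u'$, multiply by $s^it^n$, and sum. We obtain \eqref{E:rec} with
\[
\theta=(1+t)\sum_{p\geq2}\kappa^{p-1}s^{p-1}t^p=\frac{(1+t)tz}{1-z}=\frac{45}{116}.
\]

\emph{Case 2: $udu^{-1}=d$.} Here we bound the kernel of $x_u$. Let $E_2\subset C^{d'}$ be spanned by the words containing at most one $u$. Let $E_3$ be spanned by these and the words with tail $(u,u)$. We have subcomplexes $C^d\subset E_1\subset E_2\subset E_3$, and we claim that both maps
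\[
N_i(n-1)=H_{i+1}(E_1/C^d)\to H_{i+1}(E_2/C^d)\to H_{i+1}(E_3/C^d)
\]
are injective.

For the first map, cut along the unique arc from $*$ with label $u$. Then $E_2/C^d$ becomes a complex of systems on $\M_{n-1}$ with arcs from two corners, with labels in $d$. Slide the second corner to the first. This conjugates the labels of its arcs by $u$, so they stay in $d$. With a sign $-1$ for each arc moved, we obtain a chain map to $C^d$. It is the identity on the systems with no arcs at the second corner, so it gives a left inverse to the first map.

For the second map, $E_3/E_2$ is a shift of $C^d(u,u)$. The connecting homomorphism factors through the difference of the two forgetful maps $C^d(u,u)\to C^d(u)$. By Lemma~\ref{L:ops}(2), this difference induces $x_u-x_u=0$. This proves the claim.

By the claim, the kernel of $x_u$ on $N_i(n-1)$ embeds in the kernel of $H_{i+1}(E_3/C^d)\to H_i(C^d)$, which is a quotient of $H_{i+1}(E_3)$. The tails in $C^{d'}/E_3$ have length $p\geq3$ and contain a second $u$, so there are at most $(p-1)\kappa^{p-2}$ of length $p$. The long exact sequence of $E_3\subset C^{d'}$ therefore gives
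\begin{equation}\label{E:ker}
\dim\ker\bigl(x_u|N_i(n-1)\bigr)\leq\dim N^{d'}_{i+1}(n)+\sum_{p\geq3}(p-1)\kappa^{p-2}\dim N_{i+2-p}(n-p).
\end{equation}
By Lemma~\ref{L:ops}(3), $\dim N_i(m)\leq\sum_{m'\geq m}\dim\ker(x_u|N_i(m'))$. Hence
\[
\sum_mt^m\dim N_i(m)\leq\frac t{t-1}\sum_mt^m\dim\ker(x_u|N_i(m)).
\]
Together with \eqref{E:ker}, this gives \eqref{E:rec} with
\[
\theta=\frac t{t-1}\sum_{p\geq3}(p-1)\kappa^{p-2}s^{p-2}t^{p-1}=\frac{t^2}{t-1}\Bigl(\frac1{(1-z)^2}-1\Bigr)=\frac{1647}{1682}.\qedhere
\]
\end{proof}

\begin{corollary}\label{C:stab}
We have $\sum_is^ib_i(\M_\un)=O(1)$. For the maps $y_{j,i}:H_i(\M_\un)\to H_i(\M_{\un+e\underline1_j})$ induced by $y_j$, we have
\[
\sum_is^i(\dim\ker y_{j,i}+\dim\coker y_{j,i})=O(t^{-n_j}).
\]
\end{corollary}

\begin{proof}
For $J\subset\{1,\dots,b\}$, let $Q_i^J(\un)$ be the $i$th homology of $\M_\un$ with coefficients in the subcomplex of $C^\emptyset$ that uses only clusters with colors in $J$. For $l\notin J$, cutting gives an exact sequence
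\[
Q_i^J(\un-e\underline1_l)\to Q_i^J(\un)\to Q_i^{J\cup\{l\}}(\un).
\]
Iterating, $\dim Q_i^J(\un)$ is at most the sum of $\dim Q_i^{\{1,\dots,b\}}(\underline m)$ over the types $\underline m$ with $m_j=n_j$ for all $j\in J$. Hence
\[
\sum_is^i\dim Q_i^J(\un)\leq t^{-\sum_{j\in J}n_j}\|N^\emptyset\|_\infty .
\]
Now $Q^\emptyset$ is the homology of $\M$, and $Q^{\{j\}}$ is the homology of the cone of $y_j$.
\end{proof}

\section{Stable homology and components}\label{S:stable}

Let $U=\prod_{g\in c}y_g$, which maps $\M^+$ into $\M$. Let $\Hur$ be the space $\M^+$ of a disc with no marked points. The monoid $\pi_0\Hur$ has the same presentation as $\hat G$, and each generator divides the central element $U$. So $(\pi_0\Hur)[U^{-1}]=\hat G$. We use the following theorem of Landesman and Levy.

\begin{theorem}[{\cite[Theorem 1.4.2]{LL2}}]\label{T:LL}
Let $\Sigma$ be a disc with no marked points. If $\min\un$ is large enough in terms of $i$ and $c$, then $H_i(Z)\to H_i(\Conf_\un)$ is an isomorphism for each component $Z$ of $\M_\un$.
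\end{theorem}

We also need a computation of rack homology, whose proof is that of Etingof and Gra\~na \cite{EG}. Let $V=\Q[c]$, on which $\hat G$ acts by conjugation. For a $\Q[\hat G]$-module $\Lambda$, let $R(\Lambda)$ be the complex with $R_p=V^{\otimes p}\otimes\Lambda$ and
\[
\partial(h_1,\dots,h_p;\lambda)=\sum_{l=1}^p(-1)^l\bigl((h_1,\dots,\widehat{h_l},\dots,h_p;\lambda)-(h_1,\dots,h_{l-1},{}^{h_l}h_{l+1},\dots,{}^{h_l}h_p;[h_l]\lambda)\bigr),
\]
where ${}^hg=hgh^{-1}$.

\begin{lemma}\label{L:rack}
If $\hat G$ acts on $\Lambda$ through a finite quotient, then the projection from $R(\Lambda)$ to $\bigoplus_p(V_{\hat G})^{\otimes p}\otimes\Lambda_{\hat G}$, with zero differential, is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The group $\hat G$ acts diagonally on $R$ by chain maps, and $\partial(g\otimes\xi)=[g]\xi-\xi-g\otimes\partial\xi$. So it acts trivially on homology, and $H_*(R)=H_*(R^{\hat G})$. If $\sum_gg\otimes\xi_g$ is invariant, then $[g]\xi_g=\xi_g$, so its boundary is $-\sum_gg\otimes\partial\xi_g$. Hence $R^{\hat G}$ is the direct sum of $\Lambda^{\hat G}$ and a shift of $(V\otimes R)^{\hat G}$. Thus $H_0(R)=\Lambda^{\hat G}$ and $H_p(R)=V^{\hat G}\otimes H_{p-1}(R)$. By induction, $(V^{\hat G})^{\otimes p}\otimes\Lambda^{\hat G}$ maps isomorphically to $H_p(R)$. It also maps isomorphically to the coinvariants.
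\end{proof}

\begin{proposition}\label{P:stable}
Let $\Sigma$ be arbitrary.
\begin{enumerate}
\item If $Z$ is a component of $\M_\un$, then the kernel of $H_i(Z)\to H_i(\Conf_\un)$ is killed by a power of $U$.
\item Let $P,P'\in\M^+$ have the same type and boundary datum. Then $\inv(P')\in\inv(P)+H_2(G,c)$. If $\inv(P')=\inv(P)$, then $U^kP$ and $U^kP'$ lie in the same component for large $k$. For large $k$, each element of $\inv(P)+H_2(G,c)$ is the invariant of a connected cover with the type and boundary datum of $U^kP$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose disjoint oriented arcs $\alpha_1,\dots,\alpha_r$, with endpoints in $\partial\Sigma\setminus I$, that cut $\Sigma$ into a disc $\Delta$. Adding marked points only replaces $\M^+$ by a disjoint union of copies of itself, so we may assume that the endpoints are marked. Give a branch point on $\alpha_a$ the label obtained by traveling to it from the start of $\alpha_a$ along the right side. For a tuple of words $w=(w_1,\dots,w_r)$, let $\mathcal S(w)\subset\M^+$ be the locus where the branch points on $\alpha_a$ have labels $w_a$ for each $a$. It is a submanifold of codimension $|w|=\sum|w_a|$ with trivialized normal bundle. Filtering by $|w|$ gives a spectral sequence
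\[
E^1_{p,m}=\bigoplus_{|w|=p}H_m(\mathcal S(w))\Longrightarrow H_{p+m}(\M^+).
\]
Its first differential is the alternating sum, over the points on the arcs, of the difference between pushing the point off to the left and to the right. A push to the left does not change the other labels. A push to the right of a point with label $g$ conjugates the later labels on the same arc. We name the sides so that $h$ becomes $ghg^{-1}$.

Remove from $\partial\Sigma\cup\bigcup\alpha_a$ a short boundary segment just beyond $*$. Let $\mathcal B$ be the finite set of isomorphism classes of $G$-bundles on the resulting graph, trivialized over $I$ and the marked points. The surface is obtained by attaching $\Delta$ to this graph along an interval, so $\mathcal S(\emptyset)=\mathcal B\times\Hur$. Using parallel copies of the arcs slightly to their right, we get $\mathcal S(w)\simeq\mathcal B\times\Hur$ in the same way. On each copy of $\Hur$, a push to the left is a map $x_{g}$ for some $g\in c$.

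Now invert $U$ and work in a fixed type. All pushes to the left become isomorphisms on homology. We use them to identify each $H_m(\mathcal S(w))[U^{-1}]$ with $\Lambda_m=H_m(\mathcal S(\emptyset))[U^{-1}]$. On the stratum with a single point, on $\alpha_a$ and with label $g$, the push to the right is also an isomorphism, by symmetry. So it defines an automorphism $\tau_{a,g}$ of $\Lambda_m$. Pushes of different points commute. Hence, on any stratum, pushing a point of $\alpha_a$ with label $g$ to the right acts on $\Lambda_m$ by $\tau_{a,g}$. Pushing two points to the right in either order shows that $\tau_{a,g}\tau_{a,h}=\tau_{a,ghg^{-1}}\tau_{a,g}$, and that the operators for different arcs commute. So $\hat G^r$ acts on $\Lambda_m$, and the row $E^1_{*,m}[U^{-1}]$ is the total complex obtained by applying $R$ to $\Lambda_m$ once for each factor.

Let $\bar\Lambda_m$ be the stable $m$th homology of the colored configuration spaces of $\Delta$. Theorem~\ref{T:LL} gives $\Lambda_m=\Lambda_0\otimes\bar\Lambda_m$. The group $\hat G^r$ permutes the finite basis of $\Lambda_0$ given by the stable components. It acts trivially on $\bar\Lambda_m$, since both pushes add a point of the same color at the boundary of $\Delta$. Applying Lemma~\ref{L:rack} once for each factor, we get
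\[
E^2_{p,m}[U^{-1}]=\bigoplus_{p_1+\dots+p_r=p}(V_{\hat G})^{\otimes p}\otimes(\Lambda_0)_{\hat G^r}\otimes\bar\Lambda_m .
\]
Here $(\Lambda_0)_{\hat G^r}=H_0(\M^+)[U^{-1}]$, and $V_{\hat G}$ has the colors as a basis. The right side is therefore the corresponding term for $\coprod_Z\Conf_{\un(Z)}$, where $Z$ runs over the components of $\M^+$ and $\un(Z)$ is the type of $Z$. The isomorphism is induced by the natural map $\M^+\to\coprod_Z\Conf_{\un(Z)}$. So that map is an isomorphism on homology after inverting $U$, which proves (1).

For (2), note that $\tau_{a,g}$ preserves the stable component in $\M^+$, multiplies the holonomy along $\alpha_a$ by $g^{\pm1}$, and fixes the holonomy along the other arcs. Since $c$ generates $G$, we may assume, after applying a power of $U$, that $P$ and $P'$ lie in $\mathcal S(\emptyset)$ with the same coordinate in $\mathcal B$. Their restrictions to $\Delta$ then have the same type and boundary monodromy. So their classes in $\hat G$ differ by an element $\delta\in H_2(G,c)$, and by the definition of the obstruction their invariants differ by $\pm\delta$. If $\delta$ is trivial, the restrictions lie in the same component of $\Hur$ after applying a power of $U$. After applying a power of $U$, we can also change the class of the restriction to $\Delta$ by any $\delta$.
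\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:top}]
Part (1) is in Corollary~\ref{C:stab}.

The map $H_i(Z)\to H_i(\Conf_\un)$ is surjective by transfer, and its kernel is killed by a power of $U$. By Lemma~\ref{L:nilp}, $U$ differs on $H_i(\M)$ from $\prod_jy_j^{|c_j|}$ by a nilpotent operator that commutes with it. So the kernel is killed by a power of $y_1\cdots y_b$. The kernel of a composite has dimension at most the sum of the dimensions of the kernels of its factors. By Corollary~\ref{C:stab}, the sum in (2) is $O(\sum_j\sum_{k\geq0}t^{-n_j-ke})$, which proves (2).

By Corollary~\ref{C:stab} in degree $0$, there is an $m_0$ such that $y_j$ is a bijection on components of $\M_\un$ whenever $n_j\geq m_0$. It preserves the boundary datum and $\inv$. By Lemma~\ref{L:nilp}, $U$ acts on $\pi_0\M$ as a monomial in the $y_j$. So the types $\un$ in (3) all have the same set of components, and one of these components comes from $U^kP_0$. Now (3) follows from Proposition~\ref{P:stable}(2).
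\end{proof}

\section{Counting covers over finite fields}\label{S:count}

Let $X/\F_q$ be the smooth projective curve with function field $K_0$. Let $G,c,e$ be as above. Assume that $(q,|G|)=1$ and that $c$ is closed under taking powers prime to $|G|$. Fix a non-empty finite set $T$ of places, and homomorphisms $\rho_v:\Gal_{K_{0,v}}\to G$ for $v\in T$.

Fix a generator $\zeta$ of $\varprojlim\mu_m(\overline\F_q)$. It gives a generator of tame inertia at each geometric point. So a $G$-cover of $X_{\overline\F_q}$ whose inertia generators at the branch points outside $T$ lie in $c$ has a type $\un$, which counts those points. Frobenius permutes the colors through the $q$th power map, and we call $\un$ \emph{rational} if it is invariant. For rational $\un$, let $\Conf_\un$ now denote the colored configuration space of $X\setminus T$, with the $\F_q$-structure in which Frobenius also permutes the colors.

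Let $\mathcal W_\un^G$ parametrize the geometrically connected $G$-covers of type $\un$ together with an isomorphism, over the punctured formal disc at each point above $v\in T$, to the torsor defined by $\rho_v$. These objects have no automorphisms. By the deformation and specialization theory of covers with group of order prime to the characteristic \cite[Expos\'e XIII]{SGA1}, $\mathcal W_\un^G$ is a finite \'etale scheme over $\Conf_\un$.

The same construction applies over the Witt vectors of $\overline\F_q$, after lifting $X$, the points above $T$, and formal coordinates at them; the local torsors are Kummer covers, so they lift as well. The ordered configuration space is the complement of a relative normal crossings divisor in a smooth proper scheme, namely the fiber over $T$ of a forgetful map between Fulton--MacPherson spaces \cite{FM}. A finite \'etale cover of such a complement has the same $\ell$-adic cohomology on its geometric special and generic fibers, compatibly with finite group actions (see \cite[Proposition 7.7]{EVW}). So the geometric components of $\mathcal W^G_\un$, and their Betti numbers, are those of the part of $\M_\un$ with one fixed boundary datum. Here $\Sigma$ has the genus of $X$ and one boundary circle for each geometric point of $T$. The same comparison holds for $\Conf_\un$ and for disconnected covers.

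The invariant also makes sense over $\overline\F_q$, since $|\tilde G|$ is prime to $q$. It is the obstruction in $H^2_c(X_{\overline\F_q}\setminus(T\cup D),A)=A(-1)$ to extending the chosen local lifts, and it is compatible with specialization. The local lifts at a point form a torsor under $A(-1)$, and changing one of them translates the obstruction by the same element, up to a fixed sign.

Let $f_G(\un)$ be the number of geometric components of $\mathcal W^G_\un$ fixed by Frobenius. Let $\mathcal N_G(\un)$ be the number of homomorphisms $\Gal_{K_0}\to G$ of type $\un$ that are surjective on $\Gal_{K_0\overline\F_q}$ and restrict to a conjugate of $\rho_v$ for each $v\in T$.

\begin{proposition}\label{P:count}
Suppose $q\geq(16\kappa)^2$. For rational $\un$, we have $f_G(\un)=O(1)$ and
\[
\mathcal N_G(\un)=\frac{|G|}{\prod_{v\in T}|Z_G(\rho_v)|}\,f_G(\un)\,|\Conf_\un(\F_q)|+O\bigl(q^{|\un|}t^{-\min\un}\bigr).
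\]
Moreover, $q^{-|\un|}|\Conf_\un(\F_q)|$ is bounded, and has a positive limit as $\min\un\to\infty$.
\end{proposition}

\begin{proof}
Counting the choices of local isomorphisms gives $|\mathcal W_\un^G(\F_q)|=\mathcal N_G(\un)\prod_v|Z_G(\rho_v)|/|G|$. Only the components fixed by Frobenius have rational points, and there are $O(1)$ components by Theorem~\ref{T:top}(1). Let $Z$ be a fixed one. The cohomology of $\Conf_\un$ is a Frobenius-stable direct summand of that of $Z$. By the trace formula, Poincar\'e duality, and Deligne's bounds,
\[
\bigl||Z(\F_q)|-|\Conf_\un(\F_q)|\bigr|\leq\sum_iq^{|\un|-i/2}\bigl(b_i(Z)-b_i(\Conf_\un)\bigr).
\]
Since $q^{-1/2}\leq s$, Theorem~\ref{T:top}(2) gives the formula.

For each Frobenius orbit $o$ of colors, take a variable $z_o$ that records the common value of the $n_j$ with $j\in o$. The generating function of $|\Conf_\un(\F_q)|$ is
\[
\prod_{v\notin T}\Bigl(1+\sum_{o\,:\,|o|\text{ divides }\deg v}|o|\,z_o^{\deg v/|o|}\Bigr).
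\]
Divide it by the product over $o$ of the zeta functions of $(X\setminus T)_{\F_{q^{|o|}}}$ in the variables $z_o$. At $z_o=q^{-|o|}$, the factor at $v$ of the quotient is positive, and its non-constant terms have total absolute value $O(q^{-2\deg v})$. So the quotient converges absolutely there to a positive number. The $m$th coefficient of the zeta function for $o$ is asymptotic to a positive multiple of $q^{|o|m}$. The last assertion follows by dominated convergence.
\end{proof}

\begin{lemma}\label{L:exist}
Suppose that some homomorphism $\Gal_{K_0}\to G$, unramified outside $T$, restricts to a conjugate of each $\rho_v$. Then $f_G(\un)\geq1$ for every rational $\un$ that is divisible by $e|A|$ and has $\min\un\geq m_0$.
\end{lemma}

\begin{proof}
Frobenius carries our local lifts to other local lifts. At the points of $T$, the discrepancy does not depend on the cover. At a branch point with inertia generator $g$, it is determined by the central element $[g^q][g]^{-q}$, and so depends only on the color. Hence
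\[
\inv(\operatorname{Frob}P)=\operatorname{Frob}(\inv P)+\lambda(\un),
\]
where $\lambda(\un)\in A(-1)$ depends only on $\un$ modulo $|A|$. The given homomorphism defines a cover $P_0$ of type $0$ over $\F_q$, so $\inv(P_0)$ is fixed by this affine map. By Theorem~\ref{T:top}(3), exactly one component of $\mathcal W_\un^G$ has invariant $\inv(P_0)$. It is fixed by Frobenius.
\end{proof}

Now let $H$ be an admissible $\Gamma$-group, let $G=H\rtimes\Gamma$, and take $e=|\Gamma|$. Let $c_\Gamma\subset\Gamma\setminus\{1\}$ be a generating set closed under conjugation and invertible powers. Let $c$ be the set of $G$-conjugates of elements of $c_\Gamma$. By the Schur--Zassenhaus theorem, $c$ consists of the lifts of elements of $c_\Gamma$ with the same order, and its classes correspond bijectively to those of $c_\Gamma$. The subgroup generated by $c$ is normal and contains $\Gamma$, so it is $G$ by admissibility. Thus $G$ and $\Gamma$ have the same types and the same spaces $\Conf_\un$. Put $\Omega=H_2(H,\Z)^\Gamma$.

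A lift $\tilde\rho_v:\Gal_{K_{0,v}}\to G$ of $\rho_v:\Gal_{K_{0,v}}\to\Gamma$ is \emph{unramified} if it has the same kernel as $\rho_v$ on inertia. It is \emph{split} if it has the same kernel as $\rho_v$.

\begin{lemma}\label{L:rel}
Define $f_\Gamma$ using $(\rho_v)_{v\in T}$, and $f_G$ using any unramified lifts $(\tilde\rho_v)_{v\in T}$. If $\un$ is rational and $\min\un$ is large, then $f_G(\un)=|\Omega[q-1]|\,f_\Gamma(\un)$.
\end{lemma}

\begin{proof}
The group theory here is as in the proof of \cite[Theorem 3.1]{SW}. By coprimality, $H_2(G,\Z)\cong H_2(\Gamma,\Z)\times\Omega$. The class of a commuting pair $(g,h)$ with $g\in c$ is killed by $|\Gamma|$, so it lies in the first factor, where it is the class of the image of the pair. Also, $H_2(G,c)\to H_2(\Gamma,c_\Gamma)$ is split by $\Gamma\subset G$. Hence $H_2(G,c)=H_2(\Gamma,c_\Gamma)\times\Omega$, and $\Omega$ is the prime-to-$|\Gamma|$ part of $A$. Consider the map on geometric components
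\begin{equation}\label{E:comp}
\pi_0\mathcal W_\un^G\longrightarrow\pi_0\mathcal W^\Gamma_\un\times\Omega(-1)
\end{equation}
given by the quotient by $H$ and the prime-to-$|\Gamma|$ part of $\inv$.

On inertia, $\tilde\rho_v$ is $H$-conjugate to $\rho_v$. So a geometric point of $\mathcal W_\un^\Gamma$ induces a possibly disconnected $G$-cover with the required boundary datum. By Theorem~\ref{T:top}(3), the two sides of \eqref{E:comp} are then either both empty or both torsors under $H_2(G,c)(-1)$. The map is equivariant, since the obstruction is functorial. It is therefore a bijection.

All local monodromies have order dividing $|\Gamma|$. Each has a unique lift of order dividing $|\Gamma|$ to the extension of $G$ by $\Omega$ obtained from $\tilde G$. Our lifts at the branch points are these, since $[g]^e=1$ in $\tilde G$, and we may choose the lifts at $T$ in the same way. These choices are preserved by Frobenius, so \eqref{E:comp} commutes with Frobenius. Finally, Frobenius has $|\Omega[q-1]|$ fixed points on $\Omega(-1)$.
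\end{proof}

\section{Moments and distributions of class groups}\label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:nonab}]
Let $M$ be the claimed limit and $G=H\rtimes\Gamma$. Enlarging $T$ divides the family into finitely many subfamilies, each realizable or empty. So we may assume $T\neq\emptyset$. Each $\Gamma$-extension corresponds to the same number of surjections $\rho:\Gal_{K_0}\to\Gamma$, and we count these instead. For both $G$ and $\Gamma$ we have $\kappa\leq|\Gamma||H|$, so Proposition~\ref{P:count} applies.

\emph{Surjections and lifts.} Let $\rho$ define a regular extension $K$. Consider the surjective lifts $\tilde\rho:\Gal_{K_0}\to G$ of $\rho$ that are unramified lifts at all places and split lifts at $S$. They are the surjections $G_S(K)\rtimes\Gamma\to H\rtimes\Gamma$ over $\Gamma$. There are $[H:H^\Gamma]$ sections $\Gamma\to G$, all conjugate under $H$. So the number of these lifts is
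\begin{equation}\label{E:lifts}
[H:H^\Gamma]\,|\Sur_\Gamma(G_S(K),H)| .
\end{equation}
Each of them is geometrically surjective. Indeed, the geometric image is normal with cyclic quotient and surjects onto $\Gamma$, while $G^{\mathrm{ab}}=\Gamma^{\mathrm{ab}}$ by admissibility.

Locally, $\rho_v$ has $[H:H^{\Gamma_v}]$ split lifts, by the Schur--Zassenhaus theorem. It has $|H|$ unramified lifts. To see this, let $\gamma$ be the image of a generator of tame inertia. It has $[H:H^{\gamma}]$ lifts of the same order, and for each there are $|H^\gamma|$ compatible lifts of Frobenius. Therefore, summing over the $G$-conjugacy classes that contain a lift of the given kind,
\begin{equation}\label{E:mass}
\sum_{\tilde\rho_v}\frac{|Z_\Gamma(\rho_v)|}{|Z_G(\tilde\rho_v)|}=\begin{cases}1&\text{for unramified lifts,}\\ |H^{\Gamma_v}|^{-1}&\text{for split lifts.}\end{cases}
\end{equation}

\emph{One type.} Fix a finite set $T'\supset T$, an extension of the local specification to $T'$, and a set $c_\Gamma$ as in Section~\ref{S:count}. Apply Proposition~\ref{P:count} to $\Gamma$, and to $G$ with each choice of local lifts that are unramified at $T'$ and split at $S$. By Lemma~\ref{L:rel}, \eqref{E:lifts}, and \eqref{E:mass},
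\begin{equation}\label{E:type}
\sum_{\rho\text{ of type }\un}|\Sur_\Gamma(G_S(K),H)|=M\,\mathcal N_\Gamma(\un)+O\bigl(q^{|\un|}t^{-\min\un}\bigr),\qquad\mathcal N_\Gamma(\un)=O(q^{|\un|}).
\end{equation}
This holds for all rational $\un$. When $\min\un$ is too small for Lemma~\ref{L:rel}, it just says that both counts are $O(q^{|\un|})$.

\emph{Summing over types.} Let $a$ be the least weight and $c_{\min}$ the set of elements of weight $a$, which generates $\Gamma$. Let $\beta$ be the number of Frobenius orbits of conjugacy classes in $c_{\min}$, and put $\Psi(x)=q^{x/a}x^{\beta-1}$. It suffices to prove
\begin{equation}\label{E:goal}
|\E(x)|\gg\Psi(x)\qquad\text{and}\qquad\sum_{K\in\E(x)}\bigl(|\Sur_\Gamma(G_S(K),H)|-M\bigr)=o(\Psi(x)).
\end{equation}

Choose a homomorphism $\rho_0$ realizing the local specification. Let $T'\supset T$ contain its ramified places, impose the restrictions of $\rho_0$ on $T'$, and take $c_\Gamma=c_{\min}$. The height of a field of type $\un$ is then $a|\un|+O(1)$. By Proposition~\ref{P:count} and Lemma~\ref{L:exist}, $\mathcal N_\Gamma(\un)\gg q^{|\un|}$ for all $\un$ with $\min\un$ large in a finite index subgroup of the rank $\beta$ lattice of rational types. Summing over these gives the first estimate in \eqref{E:goal}.

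For the second estimate, let $T'$ consist of $T$ and all places of degree less than $L$. First take the fields whose inertia generators at ramified places outside $T'$ all lie in $c_{\min}$. Apply \eqref{E:type} with $c_\Gamma=c_{\min}$ to each of the finitely many specifications on $T'$. These fields contribute
\[
O_L\Bigl(\sum_{a|\un|\leq x}q^{|\un|}t^{-\min\un}\Bigr)=o(\Psi(x)),
\]
where the sum is over rational types and $L$ is fixed.

For the other fields, use \eqref{E:type} with the original set $T$ and $c_\Gamma=\Gamma\setminus\{1\}$. Write a type as $(\un',\un'')$, where $\un'$ records the classes in $c_{\min}$. These fields have $|\un''|\geq L$ and $a|\un'|+(a+1)|\un''|\leq x$. So their contribution is
\[
O\Bigl(\sum_{\un',\un''}q^{|\un'|+|\un''|}\Bigr)=O\Bigl(\Psi(x)\sum_{|\un''|\geq L}q^{-|\un''|/a}\Bigr),
\]
with a constant independent of $L$. The last sum tends to $0$ as $L\to\infty$. This proves \eqref{E:goal}.
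\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
A $\Gamma$-module $H$ of order prime to $|\Gamma|$ with $H^\Gamma=0$ is admissible, and $H_2(H,\Z)=\wedge^2H$. Class field theory identifies $\Sur_\Gamma(G_S(K),H)$ with $\Sur_\Gamma(\Cl_S(K),H)$. So the limit is given by Theorem~\ref{T:nonab}, and non-emptiness follows from \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:dist}]
By \cite[Theorem 8.3]{SW}, $\nu$ is the probability measure on finite $\Z_p[\Gamma]$-modules without invariants whose $V$-moment is $|(\wedge^2V)^\Gamma[p^r]|/|V|^u$ for each such $V$. By the same theorem, any sequence of measures whose moments converge to these values converges pointwise to $\nu$. For probability measures on a countable set, this implies convergence in total variation.

Suppose the corollary fails for some $\epsilon$. Then there is a sequence of families, with $q_k\to\infty$, for which the limit superior exceeds $\epsilon$. Since $V^\Gamma=0$, every equivariant map $\Cl_S(K)\to V$ kills the image of $\Cl_S(K_0)$. By Theorem~\ref{T:main}, we can therefore choose $x_k$ in the $k$th family so that $\sum_V|\nu_{x_k}(V)-\nu(V)|>\epsilon$, while the $V$-moments of $\nu_{x_k}$ and $\nu$ differ by at most $1/k$ whenever $|V|\leq\sqrt{q_k}/(16|\Gamma|)$. Then all moments of $\nu_{x_k}$ converge to those of $\nu$, which is a contradiction.
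\end{proof}

\begin{thebibliography}{LWZB24}
\bibitem[CL84]{CL} H. Cohen and H. W. Lenstra, Jr., \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. 1068, Springer, 1984, 33--62.
\bibitem[CM90]{CM} H. Cohen and J. Martinet, \emph{\'Etude heuristique des groupes de classes des corps de nombres}, J. Reine Angew. Math. 404 (1990), 39--76.
\bibitem[DW88]{DW} B. Datskovsky and D. J. Wright, \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. 386 (1988), 116--138.
\bibitem[EG03]{EG} P. Etingof and M. Gra\~na, \emph{On rack cohomology}, J. Pure Appl. Algebra 177 (2003), 49--59.
\bibitem[EL23]{EL} J. S. Ellenberg and A. Landesman, \emph{Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields}, preprint, 2023.
\bibitem[EVW16]{EVW} J. S. Ellenberg, A. Venkatesh, and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016), 729--786.
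\bibitem[FM94]{FM} W. Fulton and R. MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. 139 (1994), 183--225.
\bibitem[HW10]{HW} A. Hatcher and N. Wahl, \emph{Stabilization for mapping class groups of 3-manifolds}, Duke Math. J. 155 (2010), 205--269.
\bibitem[Liu22]{Liu} Y. Liu, \emph{Non-abelian Cohen--Lenstra heuristics in the presence of roots of unity}, preprint, 2022.
\bibitem[LL24]{LL1} A. Landesman and I. Levy, \emph{The Cohen--Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces}, arXiv:2410.22210.
\bibitem[LL25a]{LL2} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.
\bibitem[LL25b]{LL3} A. Landesman and I. Levy, \emph{The stable homology of Hurwitz modules and applications}, arXiv:2510.02068.
\bibitem[LS26]{LS} D. Loughran and T. Santens, \emph{The leading constant in Malle's conjecture}, arXiv:2606.04983.
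\bibitem[LW25]{LW} Y. Liu and K. Willyard, \emph{The imaginary case of the nonabelian Cohen--Lenstra heuristics}, 2025.
\bibitem[LWZB24]{LWZB} Y. Liu, M. M. Wood, and D. Zureick-Brown, \emph{A predicted distribution for Galois groups of maximal unramified extensions}, Invent. Math. 237 (2024), 49--116.
\bibitem[Ma26]{Ma} Z. Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\F_q[t]$}, arXiv:2611.23721.
\bibitem[RW20]{RW} O. Randal-Williams, \emph{Homology of Hurwitz spaces and the Cohen--Lenstra heuristic for function fields}, S\'eminaire Bourbaki, Expos\'e 1164, Ast\'erisque 422 (2020).
\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.
\bibitem[SW23]{SW} W. Sawin and M. M. Wood, \emph{Conjectures for distributions of class groups of extensions of number fields containing roots of unity}, arXiv:2301.00791.
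\bibitem[SW26]{SW2} W. Sawin and M. M. Wood, \emph{Distributions of unramified extensions of global fields}, arXiv:2602.21032.
\bibitem[Tot96]{Tot} B. Totaro, \emph{Configuration spaces of algebraic varieties}, Topology 35 (1996), 1057--1067.
\bibitem[Wil26]{Wil} K. Willyard, \emph{Presentations of Galois groups of unramified extensions of global fields and its predicted distribution}, arXiv:2605.14158.
\bibitem[Woo18]{W18} M. M. Wood, \emph{Cohen--Lenstra heuristics and local conditions}, Res. Number Theory 4 (2018); arXiv:1710.01350.
\bibitem[Woo21]{W21} M. M. Wood, \emph{An algebraic lifting invariant of Ellenberg, Venkatesh, and Westerland}, Res. Math. Sci. 8 (2021).
\end{thebibliography}

\end{document}
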